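\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{Maintheorem}{Theorem}
\renewcommand{\theMaintheorem}{\Alph{Maintheorem}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\pat}{\mathcal P}\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\hk}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\ess}{ess}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\FS}{FS}\DeclareMathOperator{\SG}{SG}

\title{Nil-Bohr sets and the structure of sets\\ that avoid a polynomial pattern}
\author{Claude}
\date{Autonomous unpublished manuscript}
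\begin{document}
\maketitle

\begin{abstract}
A finite family of integer polynomials is \emph{triangular} if each member is linear in its last variable, with a constant coefficient depending only on that variable. Polynomial progressions, finite sums, and all partition regular homogeneous linear systems are examples. Our main result is that a set of integers avoiding a triangular pattern is covered, up to zero Banach density, by finitely many nil-Bohr sets that avoid it too. We deduce that a triangular pattern is partition regular exactly when no congruence coloring prevents it, and we characterize nil-Bohr$_0$ sets of each step combinatorially, up to zero density. As applications, we show that IP$_0^*$ sets are dynamically central syndetic, answering a question of Glasscock and Le, and we determine which triangular patterns occur in every set of pointwise recurrence.
\end{abstract}

\tableofcontents

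\section{Introduction}

A \emph{triangular pattern} is a finite, nonempty set $\pat\subseteq\Z[v_1,\dots,v_r]$ for which there are $c_1,\dots,c_r\in\N$ such that every member of $\pat$ has the form
\[
 c_jv_j+P(v_1,\dots,v_{j-1})
\]
for some $j$, called its \emph{level}. Nothing is required of the integer polynomials $P$. For $v\in\Z^r$, write $\pat(v)=\{L(v)\mid L\in\pat\}$. A set $S\subseteq\Z$ is \emph{$\pat$-free} if it contains no set $\pat(v)$. This paper describes the $\pat$-free sets.

Many of the configurations of Ramsey theory are triangular. Among them are Schur triples $\{v_1,v_2,v_2+v_1\}$, polynomial progressions $\{v_2+P_1(v_1),\dots,v_2+P_k(v_1)\}$ with or without $v_1$ adjoined, the set $\FS(v_1,\dots,v_r)$ of nonempty subset sums, and the solutions of $x-y=P(z_1,\dots,z_k)$. So is the solution set of any partition regular system of homogeneous linear equations; see Remark~\ref{rem:rado}.

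\subsection{Motivation: local and global structure}

Dynamics supplies pattern-free sets in the form of sets of visit times
\[
 R(x,U)=\{n\in\Z\mid T^nx\in U\}.
\]
For instance, the times at which a circle rotation takes $0$ into $(1/3,2/3)$ form a sum-free set. If $(X,T)$ is a nilsystem and $U$ is open, we call $R(x,U)$ a \emph{nil-Bohr set}. If also $x\in U$, it is a \emph{nil-Bohr$_0$ set}, and a \emph{Nil$_d$-Bohr$_0$ set} when the nilsystem is $d$-step.

These cannot be the only examples. The positive cubes are sum-free and meet every nil-Bohr$_0$ set, and subtler obstructions were found by K\v r\'i\v z \cite{Kr} and Alweiss \cite{Al}. A theorem of F{\o}lner \cite{Fo} suggests the right statement. Call a set \emph{null} if its upper Banach density is zero. F{\o}lner showed that the difference set of a non-null set contains a Bohr$_0$ set up to a null set. Huang, Shao, and Ye \cite{HSY} proved the analogue for common differences of arithmetic progressions.

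For sets that avoid finite sums, the literature describes the structure locally. Bergelson, Furstenberg, and Weiss \cite{BFW} and Host and Kra \cite{HK11} showed that such a set misses a nil-Bohr$_0$ set along a sequence of long intervals; see also \cite{BDGL}. There the nilsystem depends on the intervals. Glasscock and Le \cite[Question~6.7]{GL} asked whether there is any dynamical structure valid on all of $\N$. We show that one nilsystem suffices, and that this is so for every triangular pattern.

\subsection{The main result: a structure theorem for pattern-free sets}

\begin{Maintheorem}\label{A}
Let $\pat$ be a triangular pattern and $S\subseteq\Z$. The following are equivalent.
\begin{enumerate}
\item The set $S$ is the union of a null set and finitely many $\pat$-free sets.
\item The set $S$ is a finite union of sets $C$ for which $\{v\in\Z^r\mid\pat(v)\subseteq C\}$ is null.
\item There are a nilsystem $(X,T)$, a point $x\in X$, a compact set $K\subseteq X$, and $\eps>0$ such that $S\setminus R(x,K)$ is null and $R(x,B_\eps(y))$ is $\pat$-free for every $y\in K$.
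\end{enumerate}
\end{Maintheorem}

In other words, if an arbitrary set can be finitely colored with no monochromatic copy of $\pat$, then off a null set a single nilsystem provides such a coloring. This resembles the arithmetic regularity and removal lemmas \cite{Gr}, where one discards a set of small positive density and the complexity grows as that density shrinks. Here the discarded set has density zero in all long intervals at once, and the nilsystem is finite dimensional. The theorem gives no bound on its dimension.

\subsubsection{An outline of the proof}

We work in the compactification $\Omega_1$ of $\Z$ defined by nilsequences. A \emph{local solution} of $\pat$ at $z\in\Omega_1$ is a limit of copies of $\pat$ all of whose members tend to $z$. The main step is a local-to-global principle, Theorem~\ref{transfer}: if $\pat$ has a local solution at $z$, and $S$ is non-null in every neighborhood of $z$, then $S$ contains many copies of $\pat$.

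The density of $S$ in different neighborhoods of $z$ may be witnessed by unrelated intervals, so a single Furstenberg system is not enough. We use a different invariant mean for each variable. Averaging over the last variable gives a condition on the earlier ones. We show that this condition holds, off a null set, on a full neighborhood of the local solution. The mean for the next variable is chosen only after that neighborhood is known.

The analysis of each average follows the decompositions of correlation sequences due to Bergelson, Host, and Kra \cite{BHK} and Leibman \cite{L15}. We must also show that the structured part is positive at the local solution, which need not be an integer point. To do so, we perturb the diagonal nilrotation by a small conjugation and apply Leibman's multiple recurrence theorem for nilpotent groups \cite{L98}.

\subsection{Applications}

\subsubsection{A Rado theorem for polynomial patterns}

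\begin{Maintheorem}\label{B}
Let $\pat$ be a triangular pattern. The following are equivalent.
\begin{enumerate}
\item For every $q\in\N$, there is $v\in\Z^r$ such that all members of $\pat(v)$ are congruent modulo $q$.
\item Every finite coloring of $\Z$ has a monochromatic set $\pat(v)$.
\item Every finite coloring of $\N$ has a color class $C$ for which $\{v\in\Z^r\mid\pat(v)\subseteq C\}$ is not null.
\end{enumerate}
\end{Maintheorem}

For example, $x-y=P(z_1,\dots,z_k)$ is partition regular over $\N$ if and only if $P(t,\dots,t)$ has a root modulo every integer. Partition regularity of linear systems was characterized by Rado \cite{Ra}. Triangular polynomial configurations without constant terms were shown to be partition regular by Bergelson, Johnson, and Moreira \cite{BJM}. When all members of $\pat$ have the same level, Theorem~\ref{B} is the coloring form of the intersective polynomial theorem of Bergelson, Leibman, and Lesigne \cite{BLL}.

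\subsubsection{A combinatorial characterization of nil-Bohr$_0$ sets}

Following \cite{HK11}, let $\SG_d(v_1,\dots,v_r)$ be the set of sums $v_{i_1}+\dots+v_{i_k}$ with $k\geq1$ and $1\leq i_{j+1}-i_j\leq d$ for all $j$.

\begin{Maintheorem}\label{C}
Let $A\subseteq\N$ and $d\in\N$. The following are equivalent.
\begin{enumerate}
\item There is a Nil$_d$-Bohr$_0$ set $B$ such that $(B\cap\N)\setminus A$ is null.
\item The set $\N\setminus A$ is the union of a null set and finitely many $\FS(v_1,\dots,v_{d+1})$-free sets.
\item For some $r\in\N$, the set $\N\setminus A$ is the union of a null set and finitely many $\SG_d(v_1,\dots,v_r)$-free sets.
\end{enumerate}
\end{Maintheorem}

A subset of $\N$ is \emph{IP$_r^*$} if it meets $\FS(v_1,\dots,v_r)$ for all $v\in\N^r$, and \emph{IP$_0^*$} if it is IP$_r^*$ for some $r$. Thus every IP$_{d+1}^*$ set contains a Nil$_d$-Bohr$_0$ set up to a null set. This is the global form of \cite[Theorem~2.6]{HK11}; we use the local results of that paper to identify the step. In the other direction, nil-Bohr$_0$ sets are IP$_0^*$ by Bergelson and Leibman \cite{BL}. Cao and Zhao \cite{CZ}, improving on Konieczny \cite{Ko}, showed that Nil$_d$-Bohr$_0$ sets meet $\SG_d(v_1,v_2,\dots)$ for every infinite sequence.

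The case $d=1$ says, in particular, that a Cayley graph on $\Z$ with finite clique number has finite chromatic number once a null set of generators is deleted.

\subsubsection{Dynamical syndeticity and pointwise recurrence}

A subset of $\N$ is \emph{dynamically central syndetic} if it contains the positive return times of a point to one of its neighborhoods in a minimal system. A \emph{set of pointwise recurrence} is a subset of $\N$ that meets all such sets.

\begin{Maintheorem}\label{D}
Every IP$_0^*$ set is dynamically central syndetic. Moreover, a triangular pattern occurs in every set of pointwise recurrence if and only if its polynomials have a common root modulo every positive integer.
\end{Maintheorem}

The first statement answers \cite[Question~6.7]{GL}, where the IP$_2^*$ case is proved and the IP$_3^*$ case is left open. It does not extend to IP$^*$ sets \cite{GL2}. The second extends the polynomial Brauer theorem \cite[Theorem~5.5]{GL} to all triangular patterns for which it can hold.

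\subsection{Organization of the paper}

Section~\ref{sec:pre} collects the results that we quote. The local-to-global principle is proved in Section~\ref{sec:transfer}, and local solutions are constructed in Section~\ref{sec:local}. We prove the main theorems in Section~\ref{sec:proofs} and pose two questions in Section~\ref{sec:open}.

\section{Preliminaries}\label{sec:pre}

Functions are real valued. A bounded function $f$ on $\Z^m$ is \emph{null} if every invariant mean vanishes on $|f|$. Equivalently, the averages of $|f|$ tend to zero along every F{\o}lner sequence. A set is null if its indicator function is. We identify invariant means on $\Z$ with shift-invariant probability measures on $\beta\Z$.

\subsection{Nilsystems}

A \emph{$d$-step nilmanifold} is a quotient $X=G/\Gamma$ of a $d$-step nilpotent Lie group by a discrete, cocompact subgroup. With the translation by an element of $G$, it is a \emph{nilsystem}. A \emph{polynomial map} $g:\Z^m\to G$ has the form $g(v)=a_1^{p_1(v)}\cdots a_l^{p_l(v)}$ with integer-valued polynomials $p_i$. If $G$ is connected and simply connected, these are the maps whose Mal'cev coordinates are real polynomials. We use the following facts. The first four are in \cite{L05a,L05b}; for the last, see \cite[Chapter~12]{HK18} or \cite[Appendix~E]{GT10}.

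\begin{enumerate}
\item[(N1)] An action of $\Z^m$ by translations on $X$ is distal. Each orbit closure is a nilmanifold of no greater step, on which the action is minimal and uniquely ergodic, with Haar measure as the invariant measure.
\item[(N2)] Given finitely many translations of $X$, one can embed $X$ in a nilmanifold with connected, simply connected group so that they extend to translations.
\item[(N3)] If $g$ is polynomial and $\Phi\in C(X)$, then $\Phi(g(v)x)=\Phi'(a_1^{v_1}\cdots a_m^{v_m}x')$ for some continuous function $\Phi'$ and commuting translations $a_i$ on another nilmanifold.
\item[(N4)] The closure $W$ of a polynomial orbit $(g(v)x)_{v\in\Z^m}$ is a finite union of closed orbits of a connected, closed subgroup $H$ of $G$. Along every F{\o}lner sequence, the orbit equidistributes for a measure $\mu_W$ that is a positive combination of their Haar measures. If $G$ is connected, the orbit is dense in $X$ if and only if its image in the torus $G/[G,G]\Gamma$ is dense.
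\item[(N5)] Let $Q$ be the closure of the set of cubes $(a^{\omega\cdot h}x)_{\omega\in\{0,1\}^{d+1}}$ with $a\in G$, $h\in\Z^{d+1}$, and $x\in X$. On $Q$, each coordinate is a continuous function of the others.
\end{enumerate}

\subsection{The nilpotent compactification}

A \emph{nilsequence} on $\Z^m$ is a function $v\mapsto\Phi(g(v)x)$ as in (N3). Nilsequences form an algebra that contains the periodic functions and is closed under polynomial substitution. Let $\Omega_m$ be the spectrum of its uniform closure. This is a compact Hausdorff space containing $\Z^m$ densely. Nilsequences extend continuously to it, and integer polynomial maps $\Z^l\to\Z^m$ extend to continuous maps $\Omega_l\to\Omega_m$. We use the same notation for the extensions. The sets $\{\varphi>0\}$, with $\varphi$ a nilsequence satisfying $0\leq\varphi\leq1$ and $\varphi(\xi)=1$, form a neighborhood base at $\xi$.

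By (N1) and (N3), $\Omega_m$ is an inverse limit of minimal $\Z^m$-nilsystems. In particular, each nonempty open set meets $\Z^m$ in a set to which every invariant mean gives positive mass.

The \emph{essential support} of $E\subseteq\Z^m$ is the compact set
\[
 \ess(E)=\{\xi\in\Omega_m\mid E\cap V\text{ is non-null for every neighborhood $V$ of $\xi$}\}.
\]
We have $\ess(E\cup E')=\ess(E)\cup\ess(E')$, $\ess(\Z^m)=\Omega_m$, and $\ess(\N)=\Omega_1$. By compactness, $E\setminus V$ is null for every open $V\supseteq\ess(E)$.

\begin{lemma}\label{graph}
Let $(Y,T)$ be a nilsystem and $\Phi\in C(Y)$.
\begin{enumerate}
\item For $z\in\Omega_1$ and $y\in Y$, there is a nilsequence $\theta$ with $\theta(z+n)=\Phi(T^ny)$ for all $n\in\Z$.
\item Let $\m$ be an ergodic invariant mean on $\Z$ and $\pi:\beta\Z\to Y$ a measurable equivariant map. For some $y_0\in Y$, the function $\Phi\circ\pi$ agrees $\m$-almost everywhere with the extension of $n\mapsto\Phi(T^ny_0)$.
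\end{enumerate}
\end{lemma}

\begin{proof}
A minimal subset of $\Omega_1\times Y$ contains a point $(0,y_0)$, so it is the graph of the continuous extension of $n\mapsto T^ny_0$. By distality, the orbit closure of $(z,y)$ is minimal. This gives (1).

For (2), push $\m$ forward to $\Omega_1\times Y$ by the canonical map and $\pi$. The resulting measure is ergodic. For each nilsystem factor $Y'$ of $\Omega_1$, its support projects to an orbit closure in $Y'\times Y$, which is minimal. Hence the support is minimal, and so it is such a graph.
\end{proof}

\subsection{Results from ergodic theory}

For an invertible system $(X,\mu,T)$, let $(X^{[s]},\mu^{[s]},T^{[s]})$ be the cubic system of Host and Kra \cite{HK05,HK18}. Write $f^{[s]}$ for the $2^s$-fold tensor power of $f$. The seminorms defined by $\hk f_s^{2^s}=\int f^{[s]}\,d\mu^{[s]}$ satisfy $\hk{f^{[s]}}_l=\hk f_{s+l}^{2^s}$. On $\beta\Z$, we apply the following results in the separable factor generated by the functions concerned.

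\begin{enumerate}
\item[(E1)] An ergodic system has a factor $\mathcal Z_s$, an inverse limit of $s$-step nilsystems, such that $\hk{f-\mathbb E(f\mid\mathcal Z_s)}_{s+1}=0$ for all bounded $f$ \cite{HK05}.
\item[(E2)] Let $P_1,\dots,P_k$ be integer polynomials on $\Z^m$, $m\geq1$, with nonconstant pairwise differences. There is $l$ with the following property. In any system, if the $f_i$ are bounded and $\hk{f_i}_l=0$ for some $i$, then the averages of $\int\prod_iT^{P_i(u)}f_i\,d\mu$ tend to zero along every F{\o}lner sequence. This is \cite{L05c}, combined with the ergodic decomposition.
\item[(E3)] For $s,k\in\N$ and $\eta>0$, there are $M\in\N$ and $\delta_0>0$ with the following property. If $T_1,\dots,T_k$ generate a nilpotent group of measure preserving transformations of step at most $s$, and $\mu(E)\geq\eta$, then $\mu(E\cap\bigcap_iT_i^{-t}E)\geq\delta_0$ for some $1\leq t\leq M$.
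\end{enumerate}

Without uniformity, (E3) is the main theorem of \cite{L98}. To obtain uniformity, let $\Lambda$ be the free $s$-step nilpotent group on $k$ generators. The invariant measures on $\{0,1\}^\Lambda$ giving the basic cylinder mass at least $\eta$ form a compact set, and the measure of each intersection is a continuous function on it.

We record two standard consequences of (N5). For the second, compare \cite[Section~11]{GT10} and \cite[Section~3]{HK11}.

\begin{lemma}\label{cubes}
Let $X=G/\Gamma$ be a $d$-step nilmanifold, $\Phi\in C(X)$, and $\eps>0$.
\begin{enumerate}
\item There is $J\in\N$ such that, for all $b\in G$ and $x\in X$, some $1\leq j\leq J$ satisfies $|\Phi(b^jx)-\Phi(x)|<\eps$.
\item There is $C>0$ such that, for all $b\in G$, $x\in X$, invariant means $\m$ on $\Z$, and $f\in L^\infty(\m)$ with $|f|\leq1$,
\[
 \Big|\int\Phi(b^nx)f(n)\,d\m(n)\Big|\leq\eps+C\hk f_{d+1}.
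\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Partition $X$ into finitely many cells of small diameter. Color $h\in\Z^d$ by the list of cells containing $b^{\omega\cdot h}x$, $\omega\in\{0,1\}^d$. The multidimensional van der Waerden theorem gives a monochromatic set $\{h,h+je_1,\dots,h+je_d\}$, with $j\geq1$ bounded in terms of $d$ and the number of cells. For each $\omega\neq0$, the points $b^{\omega\cdot h+j}x$ and $b^{\omega\cdot h}x$ then share a cell. So the cubes with parameters $(h,j)$ and $(h,0)$ are close at every vertex but one. By (N5), they are close at that vertex too, where their entries are $b^jx$ and $x$.

(2) By (N5) and the Stone--Weierstrass theorem, $\Phi(x_0)$ is within $\eps$, uniformly on $Q$, of a finite sum of products $\prod_{\omega\neq0}\Phi_\omega(x_\omega)$ of continuous functions. Substitute $x_\omega=b^{n+\omega\cdot h}x$, integrate against $f$, and average over $h_1,\dots,h_{d+1}$. By the Cauchy--Schwarz--Gowers inequality, each product contributes at most $\hk f_{d+1}\prod\|\Phi_\omega\|_\infty$.
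\end{proof}

\section{From local solutions to global ones}\label{sec:transfer}

A \emph{local solution} of $\pat$ at $z\in\Omega_1$ is a point $\xi\in\Omega_r$ with $L(\xi)=z$ for all $L\in\pat$. This section is devoted to the following theorem.

\begin{theorem}\label{transfer}
Let $\pat$ be a triangular pattern and $S\subseteq\Z$. If $\pat$ has a local solution at a point of $\ess(S)$, then $\{v\in\Z^r\mid\pat(v)\subseteq S\}$ is not null.
\end{theorem}

\subsection{Characteristic factors for weighted correlations}

Let $m\geq1$, let $P_1,\dots,P_k$ be as in (E2), and let $\varphi$ be a nilsequence on $\Z^m\times\Z$. By (N2) and (N3), we may write
\begin{equation}\label{weight}
 \varphi(u,n)=\Phi_X(a_X^ng(u)x_0)
\end{equation}
on a $d$-step nilmanifold $X=G_X/\Gamma_X$ with $G_X$ connected, where $g$ is polynomial. For an invariant mean $\m$ on $\Z$ and $f\in L^\infty(\m)$, put
\[
 c_f(u)=\int\varphi(u,n)\prod_{i=1}^kf(n+P_i(u))\,d\m(n).
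\]

\begin{lemma}\label{char}
There is $s\geq d$, depending only on $d$ and the $P_i$, such that $c_f-c_{f'}$ is null whenever $0\leq f,f'\leq1$ and $\hk{f-f'}_{s+1}=0$.
\end{lemma}

\begin{proof}
Take $l$ from (E2) and put $s=d+l$. By telescoping, it suffices to show that $\int\varphi(u,\cdot)h_u\,d\m$ is null, where $h_u=\prod_iT^{P_i(u)}f_i$, all $|f_i|\leq1$, and one of the $f_i$ is $f-f'$. We have
\[
 \hk{h_u}_{d+1}^{2^{d+1}}=\int\prod_i(T^{[d+1]})^{P_i(u)}f_i^{[d+1]}\,d\m^{[d+1]}.
\]
Since $\hk{(f-f')^{[d+1]}}_l=0$, fact (E2) shows that this nonnegative function of $u$ is null. Now apply Lemma~\ref{cubes}(2) and let $\eps\to0$.
\end{proof}

\subsection{Continuity of conditional expectations}

The next lemma is a form of the Mautner phenomenon \cite{Mo} and is closely related to Leibman's theorem on generic orbits \cite{L07}. We include a proof.

\begin{lemma}\label{mautner}
Let $W$, $H$, and $\mu_W$ be as in (N4), and let $a\in G$ preserve $W$ and $\mu_W$. For $\Phi\in C(W)$, the conditional expectation $\Psi$ of $\Phi$ on the $a$-invariant sets has a continuous version.
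\end{lemma}

\begin{proof}
The element $a$ permutes the components of $W$, which are $H$-orbits. Since stabilizers are discrete, $aHa^{-1}$ and $H$ have the same Lie algebra $\mathfrak h$, so $a$ normalizes $H$. Let $\pi$ be the unitary representation of $\langle H,a\rangle$ on $L^2(\mu_W)$. We claim that $H$ preserves the space of $a$-invariant functions.

Let $f$ be $a$-invariant. Let $D$ be its stabilizer in the universal cover $\widetilde H$, and $D^0$ the identity component of $D$. A weak Mal'cev basis identifies $\widetilde H/D^0$ with some $\R^l$ so that $\rho(Y)=\exp(Y)D^0$ is a polynomial map $\mathfrak h\to\R^l$ with $\rho(0)=0$ \cite[Section~1.2]{CG}. The vector $\pi(\exp Y)f$ is a continuous function of $\rho(Y)$, and it equals $f$ only on the discrete set $D/D^0$. As $\Ad(a)$ is unipotent, the maps $n\mapsto\rho(\Ad(a)^nY)$ are polynomials of degree at most some fixed $e$.

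Suppose that the polynomial identity $\rho(\Ad(a)Y)=\rho(Y)$ fails. Then it fails along a sequence $Y_j\to0$. Choose $\eps>0$ so that $D/D^0$ has no nonzero point of norm at most $2^{e+1}\eps$. Let $n_j\geq0$ be least such that $\rho_j=\rho(\Ad(a)^{n_j}Y_j)$ has norm greater than $\eps$. Then $n_j\to\infty$, and the vanishing of $(e+1)$-st differences gives $|\rho_j|\leq2^{e+1}\eps$ for large $j$. However,
\[
 \|\pi(a^{n_j}\exp(Y_j)a^{-n_j})f-f\|_2=\|\pi(\exp Y_j)f-f\|_2\longrightarrow0.
\]
So every limit point of $(\rho_j)$ lies in $D/D^0$, a contradiction. The identity therefore holds, and it gives $\pi(a)\pi(\exp Y)f=\pi(\exp Y)f$. This proves the claim.

The conditional expectation thus commutes with $H$. Hence
\[
 \|\pi(h)\Psi-\Psi\|_\infty\leq\|\pi(h)\Phi-\Phi\|_\infty\longrightarrow0
\]
as $h$ tends to the identity. So $\Psi$ is an $L^\infty$ limit of its convolutions with continuous bump functions on $H$. These are continuous because $H$ is transitive on each component of $W$.
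\end{proof}

\subsection{Positivity on the diagonal}

\begin{lemma}\label{positive}
Let $X=G_X/\Gamma_X$ be a nilmanifold, $\Phi_X:X\to[0,1]$ continuous, $s,k\in\N$, and $\eta\in(0,1)$. There is $\delta>0$ with the following property.

Let $(Y,a_Y)$ be a minimal $s$-step nilsystem with Haar measure $\mu_Y$, and let $\theta,F:Y\to[0,1]$ be continuous with $\int\theta F\,d\mu_Y\geq2\eta$. Put $a=(a_X,a_Y,\dots,a_Y)$, where $a_X\in G_X$, and $\Phi=\Phi_X\otimes F^{\otimes k}$. Let $W\subseteq X\times Y^k$ and $\Psi$ be as in Lemma~\ref{mautner}. If $w_*=(x,y,\dots,y)\in W$ satisfies $\Phi_X(a_X^nx)=\theta(a_Y^ny)$ for all $n\in\Z$, then $\Psi(w_*)\geq\delta$.
\end{lemma}

It is essential that $\delta$ does not depend on $Y$ or $F$.

\begin{proof}
Take $J$ from Lemma~\ref{cubes}(1) for $\Phi_X$ and $\eta/2$. Take $M$ and $\delta_0$ from (E3) for $s$, $kJ$, and $\eta$. Put
\[
 \delta=\delta_0(\eta/2)^{k+1}(JM)^{-2}.
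\]
Let $O$ be the orbit closure of $w_*$ under $a$, with invariant measure $\mu_O$. Its points have the form $(x',y',\dots,y')$ with $\Phi_X(x')=\theta(y')$, and $y'$ has distribution $\mu_Y$ under $\mu_O$. The set $E=\{\theta\geq\eta\}\cap\{F\geq\eta\}$ has $\mu_Y(E)\geq\eta$.

Let $b=(b_X,b_1,\dots,b_k)$ be any translation of $X\times Y^k$, and put $I(n)=\int\Phi(b^nw)\,d\mu_O(w)$. Fix $n\in\N$. By (E3), applied to the translations $b_i^{jn}$, there is $t\leq M$ such that
\[
 E'=E\cap\bigcap_{i\leq k,\ j\leq J}b_i^{-jtn}E
\]
has measure at least $\delta_0$. For each point of $O$ with $y'\in E'$, there is $j\leq J$ with $\Phi_X(b_X^{jtn}x')\geq\eta/2$. Therefore
\[
 \sum_{j\leq J}\sum_{t\leq M}I(jtn)\geq\delta_0(\eta/2)^{k+1}.
\]
Sum over $n\leq N$. Each integer up to $JMN$ occurs at most $JM$ times as $jtn$, so
\begin{equation}\label{lower}
 \limsup_{N\to\infty}\frac1N\sum_{n=1}^NI(n)\geq\delta.
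\end{equation}

We now choose $b$. Let $W_0$ be the set of full $\mu_W$-measure on which the ergodic averages of $\Phi$ under $a$ converge to $\Psi$. For each $w\in W$, almost every $h\in H$ satisfies $h^{-1}w\in W_0$. Given $\eps>0$, Fubini's theorem provides $h\in H$ such that $h^{-1}w\in W_0$ for $\mu_O$-almost every $w$, and so close to the identity that it changes $\Phi$ and $\Psi$ uniformly by less than $\eps$. Take $b=hah^{-1}$. Then $\Phi(b^nw)\leq\Phi(a^nh^{-1}w)+\eps$, so the left side of \eqref{lower} is at most
\[
 \int\Psi(h^{-1}w)\,d\mu_O(w)+\eps\leq\Psi(w_*)+2\eps.
\]
Here we used that the continuous, $a$-invariant function $\Psi$ is constant on $O$. Let $\eps\to0$.
\end{proof}

\subsection{Adding one variable}

\begin{lemma}\label{step}
Let $m\geq0$, $c\in\N$, and $L_i(u,n)=cn+P_i(u)$ for $1\leq i\leq k$, where the $P_i$ are integer polynomials on $\Z^m$. Let $\xi\in\Omega_{m+1}$ have projection $\xi'\in\Omega_m$ and satisfy $L_i(\xi)=z$ for all $i$. If $E\subseteq\Z^m$ and $S\subseteq\Z$ satisfy $\xi'\in\ess(E)$ and $z\in\ess(S)$, then $\xi$ lies in the essential support of
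\[
 E^+=\{(u,n)\mid u\in E\text{ and }L_i(u,n)\in S\text{ for all }i\}.
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be a nilsequence with $0\leq\varphi\leq1$ and $\varphi(\xi)=1$. We must show that $E^+\cap\{\varphi>0\}$ is not null.

\emph{Reductions.} Let $\iota(u,n)=(u,cn)$. Define $\widetilde\varphi(u,n)=\varphi(u,n/c)$ if $c\mid n$, and $\widetilde\varphi(u,n)=0$ otherwise. This is a nilsequence, since by (N2) we may substitute $n/c$ in a polynomial map and then multiply by a periodic function. It satisfies $\widetilde\varphi(\iota\xi)=1$. The map $\iota$ sends $E^+\cap\{\varphi>0\}$ onto the corresponding set for $\widetilde\varphi$ and the polynomials $n+P_i(u)$, and it sends null sets to null sets. So we may assume that $c=1$.

Discard repetitions among the $P_i$. No two of them differ by a nonzero constant $j$, because a periodic function separates $z$ from $z+j$. If $m=0$, then $k=1$, the map $L_1$ is a translation, and the lemma is immediate. Assume that $m\geq1$. Write $\varphi$ as in \eqref{weight}, with $0\leq\Phi_X\leq1$, and take $s$ from Lemma~\ref{char}.

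\emph{Choosing a mean.} By Lemma~\ref{graph}(1), there is a nilsequence $\theta$, arising from $(X,a_X)$ and $\Phi_X$, such that
\begin{equation}\label{theta}
 \theta(z+n)=\varphi(\xi+(0,n))\quad\text{for all }n\in\Z.
\end{equation}
Since $\theta(z)=1$ and $z\in\ess(S)$, some invariant mean $\m$ has $\int\theta1_S\,d\m>0$. Passing to an extreme point, we take $\m$ ergodic. Let $F_0$ be the conditional expectation of $1_S$ on the factor $\mathcal Z_s$ of the system generated by $1_S$. It is positive almost everywhere on $\{1_S=1\}$, so
\[
 \eta=\frac13\int\theta F_0\,d\m>0.
\]
Take $\delta$ from Lemma~\ref{positive} for $\Phi_X$, $s$, $k$, and $\eta$.

\emph{Passing to a nilmanifold.} By (E1) and Lemma~\ref{graph}(2), there is a nilsequence $F$ with values in $[0,1]$, arising from an $s$-step nilsystem, such that
\[
 \|F-F_0\|_{L^1(\m)}<\min(\eta,\delta/4k).
\]
Then $\int\theta F\,d\m\geq2\eta$ and $|c_F-c_{F_0}|\leq\delta/4$. By Lemma~\ref{char}, the function $c_{1_S}-c_{F_0}$ is null.

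Passing to an orbit closure in a product, regard $\theta$ and $F$ as continuous functions on one minimal $s$-step nilsystem $(Y,a_Y)$, evaluated along the orbit of a point $y_0$. Unique ergodicity gives $\int\theta F\,d\mu_Y\geq2\eta$. Consider the polynomial orbit
\[
 w(u,n)=\big(a_X^ng(u)x_0,\ a_Y^{n+P_1(u)}y_0,\ \dots,\ a_Y^{n+P_k(u)}y_0\big),
\]
with closure $W$. Define $a$ and $\Phi$ as in Lemma~\ref{positive}. Since $w(u,n+1)=aw(u,n)$, the element $a$ preserves $W$ and $\mu_W$. Let $\Psi$ be given by Lemma~\ref{mautner}. Then $\psi(u)=\Psi(w(u,n))$ does not depend on $n$, and is a nilsequence on $\Z^m$.

The map $w$ extends continuously to $\Omega_{m+1}$. Because all $L_i(\xi)$ equal $z$, the point $w(\xi)$ has the form $(x,y,\dots,y)$. By \eqref{theta}, it satisfies the hypothesis of Lemma~\ref{positive}. Hence
\[
 \psi(\xi')=\Psi(w(\xi))\geq\delta.
\]

We claim that $c_F-\psi$ is null. Put $B_N=|N^{-1}\sum_{j=1}^N(\Phi-\Psi)\circ a^j|\in C(W)$. By the invariance of $\m$,
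\[
 |c_F(u)-\psi(u)|\leq\int B_N(w(u,n))\,d\m(n).
\]
Apply any invariant mean in $u$. The iterated mean is invariant on $\Z^{m+1}$, so by (N4) the right side becomes $\int B_N\,d\mu_W$. This tends to zero by the mean ergodic theorem, which proves the claim.

\emph{Conclusion.} The set $V=\{\psi>3\delta/4\}$ is a neighborhood of $\xi'$. The estimates above give $c_{1_S}(u)\geq\delta/4$ for all $u\in V\cap\Z^m$ outside a null set. Since $\xi'\in\ess(E)$, some invariant mean $\m'$ on $\Z^m$ gives $E\cap V$ positive mass. Therefore
\[
 \iint\varphi\,1_{E^+}\,d\m(n)\,d\m'(u)=\int1_E\,c_{1_S}\,d\m'>0,
\]
and $E^+\cap\{\varphi>0\}$ is not null.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{transfer}]
Let $\xi$ be a local solution at $z\in\ess(S)$. For $0\leq j\leq r$, let $\xi_j\in\Omega_j$ be its projection to the first $j$ variables. Let $E_j$ be the set of points of $\Z^j$ at which all members of $\pat$ of level at most $j$ take values in $S$. Trivially $\xi_0\in\ess(E_0)$.

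If $\xi_{j-1}\in\ess(E_{j-1})$, then Lemma~\ref{step}, applied to the members of level $j$, gives $\xi_j\in\ess(E_j)$. If there are no such members, apply it instead to the single polynomial $v_j$, with $\Z$ in place of $S$. By induction, $\xi\in\ess(E_r)$, so $E_r$ is not null.
\end{proof}

\section{From congruences to local solutions}\label{sec:local}

The next theorem shows that congruences are the only obstruction to the existence of a local solution. It does not require triangularity. When one of the polynomials is zero, it is essentially the recurrence theorem for nilmanifolds in \cite{BLL}. The first step of the proof is the qualitative form of the factorization of polynomial orbits; compare \cite{GT12}.

\begin{theorem}\label{local}
Let $L_1,\dots,L_k\in\Z[v_1,\dots,v_r]$. Suppose that for every $q\in\N$ there is $v\in\Z^r$ with $L_1(v)\equiv\dots\equiv L_k(v)\pmod q$. Then $L_1(\xi)=\dots=L_k(\xi)$ for some $\xi\in\Omega_r$.
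\end{theorem}

\begin{proof}
Let $G_0/\Gamma_0$ be a nilmanifold with $G_0$ connected and simply connected, and let $a\in G_0$. Put $G=G_0^k$, $\Gamma=\Gamma_0^k$, and $g(v)=(a^{L_1(v)},\dots,a^{L_k(v)})$, and let $\Delta$ be the diagonal subgroup of $G$. Any finitely many nilsequences on $\Z$ can be realized along one orbit $(a^n\Gamma_0)$ of this kind. By compactness of $\Omega_r$, it therefore suffices to show that the closure of $g(\Z^r)\Gamma$ meets $\Delta\Gamma$.

Fix Mal'cev coordinates in which $\Gamma$ is the set of integer points. They make $G$ a unipotent algebraic group over $\Q$, and $\Delta$ a rational subgroup.

\emph{Factoring the orbit.} Write
\[
 g(v)=c\,h(v)\,\gamma(v),
\]
where $c\in G$, the polynomial map $\gamma$ has rational coefficients, and $h$ is a polynomial map into a connected rational subgroup $H$, with $h(0)$ the identity. Choose such a factorization with $\dim H$ least.

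Let $\chi:H\to\R$ be a nontrivial rational homomorphism. Then $\chi\circ h$ has an irrational coefficient. Otherwise, choosing a rational $Y$ with $\chi(\exp Y)=1$, we could move the factor $\exp(\chi(h(v))Y)$ into $\gamma$ and replace $H$ by $\ker\chi$. By Weyl's theorem and (N4), the restriction of $h$ to any coset of a finite index subgroup of $\Z^r$ is dense in $H$ modulo any rational lattice. The sequence $\gamma(v)\Gamma$ is periodic, and $H\cap\gamma(v)\Gamma\gamma(v)^{-1}$ is a rational lattice in $H$. It follows that
\begin{equation}\label{closure}
 cH\gamma(v)\Gamma\subseteq\overline{g(\Z^r)\Gamma}\quad\text{for every }v\in\Z^r.
\end{equation}

\emph{A rational double coset.} Let $\mathcal V=\{v\in\C^r\mid L_1(v)=\dots=L_k(v)\}$. By hypothesis and compactness, these equations have a solution $\zeta_p\in\Z_p^r$ for each prime $p$. Since $\Q_p$ embeds in $\C$, the set $\mathcal V$ is nonempty.

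For $v\in\mathcal V$ we have $g(v)\in\Delta(\C)$, so $\gamma(v)$ lies in the double coset
\[
 D=H(\C)\,c^{-1}\Delta(\C).
\]
Field automorphisms of $\C$ permute the double cosets and preserve $\gamma(\mathcal V)$. Hence they preserve $D$. We use two theorems of Rosenlicht: orbits of unipotent groups on affine varieties are closed \cite{R61}, and a homogeneous space of a unipotent group, all defined over $\Q$, is $\Q$-isomorphic to an affine space \cite{R63}. The first shows that $D$ is a closed subvariety, which is then defined over $\Q$. By the second, it is $\Q$-isomorphic to an affine space. Extending the coordinates of this isomorphism to polynomials on $G$ gives a polynomial map $\rho:G(\C)\to D$, with rational coefficients, that fixes $D$ pointwise.

Moreover, $D(\R)$ is connected and the orbits of the real group $H\times\Delta$ in it are open. So $D(\R)=Hc^{-1}\Delta$.

\emph{An integer point.} The coordinates of $\gamma(v)^{-1}\rho(\gamma(v))$ are rational polynomials in $v$ that vanish on $\mathcal V$, and hence at every $\zeta_p$. Let $q$ be a common denominator of their coefficients. Choose $v\in\Z^r$ congruent to $\zeta_p$ modulo $q\Z_p$ for each $p\mid q$. At this $v$, all the coordinates are integers. Thus $\rho(\gamma(v))$ belongs both to $\gamma(v)\Gamma$ and to $Hc^{-1}\Delta$. Therefore $cH\gamma(v)\Gamma$ meets $\Delta\Gamma$, and \eqref{closure} finishes the proof.
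\end{proof}

\section{Proofs of Theorems A, B, C, and D}\label{sec:proofs}

\subsection{Pattern-free sets: proof of Theorem \ref{A}}

\begin{proof}[Proof of Theorem~\ref{A}]
(1) $\Rightarrow$ (2). Let $Z$ be null and let $L\in\pat$ have level $j$. The set $\{v\mid L(v)\in Z\}$ has uniformly small density on all long segments in the $j$-th coordinate direction, so it is null. Thus the null piece also satisfies the condition in (2).

(2) $\Rightarrow$ (3). Each $z\in\ess(S)$ lies in $\ess(C)$ for one of the pieces $C$. By Theorem~\ref{transfer}, there is no local solution at $z$. Hence $z$ has a neighborhood whose intersection with $\Z$ is $\pat$-free. Indeed, if every neighborhood $V$ contained a set $\pat(v_V)$, then any cluster point of the net $(v_V)$ in $\Omega_r$ would be a local solution at $z$.

By compactness, there are nilsequences $\varphi_1,\dots,\varphi_l$ such that each set $\{n\in\Z\mid\varphi_i(n)>0\}$ is $\pat$-free and the open sets $\{\varphi_i>1/2\}$ cover $\ess(S)$. Write $\varphi_i(n)=\Phi_i(T^nx)$ on a single nilsystem, and put $K=\bigcup_i\{\Phi_i\geq1/2\}$. Then $S\setminus R(x,K)$ is null. By uniform continuity, there is $\eps>0$ such that each ball $B_\eps(y)$ with $y\in K$ lies in one of the sets $\{\Phi_i>0\}$.

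(3) $\Rightarrow$ (1). Cover $K$ by finitely many of the balls $B_\eps(y)$.
\end{proof}

\begin{remark}\label{rem:rado}
For homogeneous linear systems with a solution in $\N$, Theorem~\ref{A} has the widest possible scope. Let $\Lambda\subseteq\Z^k$ be the lattice of solutions.

Suppose that the system is partition regular, and let $I_1,\dots,I_t$ be the blocks in Rado's columns condition \cite{Ra}. Let $\Lambda_j$ consist of the solutions vanishing on $I_{j+1}\cup\dots\cup I_t$, and $\Lambda_j'$ of those members of $\Lambda_j$ that are constant on $I_j$. The columns condition says that $\Lambda_j'/\Lambda_{j-1}$ has rank one. Choose a basis of $\Lambda$ adapted to the chain $\Lambda_1'\subseteq\Lambda_1\subseteq\Lambda_2'\subseteq\cdots$, list it in reverse order, and adjust signs. This parametrizes $\Lambda$ by a triangular pattern.

If the system is not partition regular, then $S=\N$ satisfies (1) but not (3). For (3) would force $x\in K$, whereas every nil-Bohr$_0$ set contains a positive multiple of any given solution.
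\end{remark}

\subsection{Partition regularity: proof of Theorem \ref{B}}

\begin{proof}[Proof of Theorem~\ref{B}]
Clearly (3) implies (2), and coloring by residues shows that (2) implies (1). Assume (1). By Theorem~\ref{local}, the pattern has a local solution at some $z\in\Omega_1$. Since $\ess(\N)=\Omega_1$, some color class $C$ has $z\in\ess(C)$. Apply Theorem~\ref{transfer} to $C$.
\end{proof}

\subsection{Finite sums: proof of Theorem \ref{C}}

We use the following consequence of \cite[Theorem~2.10]{HK11}. If $A'\subseteq\N$ meets $\SG_d(v_1,v_2,\dots)$ for every infinite sequence in $\N$, then $A'\supseteq B'\cap I$ for some Nil$_d$-Bohr$_0$ set $B'$ and some $I\subseteq\N$ containing arbitrarily long intervals.

\begin{proof}[Proof of Theorem~\ref{C}]
(1) $\Rightarrow$ (2). Write $B=R(x,U)$ in a $d$-step nilsystem $(X,T)$, and let $y\in X\setminus U$. We claim that $R(x,V)$ is $\FS(v_1,\dots,v_{d+1})$-free for some neighborhood $V$ of $y$. Otherwise, the set $Q$ in (N5) would contain $(x,y,\dots,y)$. It also contains $(y,y,\dots,y)$, which would force $x=y$. Finitely many such neighborhoods cover $X\setminus U$, and (2) follows.

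(2) $\Rightarrow$ (3). We have $\SG_d(v_1,\dots,v_{d+1})=\FS(v_1,\dots,v_{d+1})$.

(3) $\Rightarrow$ (1). The pattern $\SG_d(v_1,\dots,v_r)$ is triangular. By Theorem~\ref{A}, the set $\N\setminus A$ is covered by a null set and nil-Bohr sets $B_1,\dots,B_l$ that avoid it. Apply the result of Host and Kra to $\N\setminus B_i$. It gives a Nil$_d$-Bohr$_0$ set $B_i'$ such that $B_i\cap B_i'$ misses arbitrarily long intervals. But $B_i\cap B_i'$ is a nil-Bohr set, so by (N1) it is either empty or syndetic. Hence it is empty. The Nil$_d$-Bohr$_0$ set $B=\bigcap_iB_i'$ satisfies (1).
\end{proof}

\subsection{Pointwise recurrence: proof of Theorem \ref{D}}

A filter $\mathcal F$ on $\N$ is \emph{idempotent} if $\{n\in\N\mid A-n\in\mathcal F\}\in\mathcal F$ for every $A\in\mathcal F$. By \cite[Theorem~B]{GL}, if all members of an idempotent filter are syndetic, then they are all dynamically central syndetic.

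\begin{proof}[Proof of Theorem~\ref{D}]
Let $\mathcal F$ consist of the subsets of $\N$ that contain $(B\cap\N)\setminus Z$ for some nil-Bohr$_0$ set $B$ and null set $Z$. This is a filter. Its members are syndetic, since $B$ has bounded gaps and $Z$ is null. If $n\in B$, then $B-n$ is a nil-Bohr$_0$ set and $Z-n$ is null, so $\mathcal F$ is idempotent. Thus every member of $\mathcal F$ is dynamically central syndetic. By Theorem~\ref{C}, every IP$_0^*$ set belongs to $\mathcal F$.

Let $S$ be a set of pointwise recurrence. It meets every member of $\mathcal F$, so $S\cap B$ is non-null for every nil-Bohr$_0$ set $B$. That is, $0\in\ess(S)$. Suppose that the members of $\pat$ have a common root modulo every $q$. Theorem~\ref{local}, applied to these polynomials together with the zero polynomial, gives a local solution at $0$. By Theorem~\ref{transfer}, the set $S$ contains $\pat(v)$ for a non-null set of $v$.

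Conversely, $q\N$ is a set of pointwise recurrence for every $q$, by \cite[Lemma~3.4]{GL}. If $\pat(v)\subseteq q\N$, then $v$ is a common root modulo $q$.
\end{proof}

\section{Open questions}\label{sec:open}

Lemma~\ref{char} rests on the structure theory of a single transformation. Patterns in higher dimensions lead to polynomial iterates of several commuting transformations.

\begin{question}
Does Theorem~\ref{A} hold for subsets of $\Z^k$, for patterns whose variables lie in $\Z^k$ and whose members are $c_jv_j$ plus a vector of polynomials in the earlier variables?
\end{question}

The first statement of Theorem~\ref{D} does not mention density, but our proof depends on invariant means.

\begin{question}
In a non-amenable group, must a set that meets every set of ordered finite products of three elements be dynamically syndetic?
\end{question}

\end{document}
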